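# Lens space surgeries on L-space homology spheres and Rasmussen's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caudell classified the knots in the Poincaré sphere with half-integer lens space surgeries. We classify the non-integer lens space surgeries on knots in all L-space homology spheres. In particular, they occur only in $S^3$ and the Poincaré sphere. We also prove Rasmussen's 2007 conjecture that the Berge and Tange lists of simple knots are complete. This solves the lens space realization problem for the class of all L-space homology spheres. The proofs use no computer calculation.

## 1. Introduction

Homology spheres are integral, $\mathcal P=\Sigma(2,3,5)$, and a lens space $L$ has $H_1(L)=\mathbb Z/p$ with $p\ge2$. We write $K(p/b)$ for surgery on a knot $K$, and $g$ for its genus. The *dual knot* is the core of the surgery torus.

### Previous results

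In $S^3$, the only nontrivial knots with non-integer lens space surgeries are torus knots [CGLS]. Greene [G1] proved that every integer lens space surgery on a knot in $S^3$ has the same lens space and dual homology class as a surgery on one of Berge's knots [Be].

In $\mathcal P$, Caudell [C] proved that exactly two knots have half-integer lens space surgeries. With [BZ], this shows that lens space surgeries on hyperbolic knots in $\mathcal P$ are integral. He also proved, with computer assistance, that an integer lens space surgery in $\mathcal P$ with $p\ge2g$ is realized by one of Tange's knots [T] with the same knot Floer homology.

These arguments of Greene and Caudell require knowing the definite lattices bounded by the homology sphere, through the theorems of Donaldson and Scaduto. They do not apply to an arbitrary L-space homology sphere, and such spheres have not been classified. In that generality, Rasmussen [R, Conjecture 1] conjectured Theorem B below and verified it by computer for $p\le100{,}000$. Tange [T, Conjecture 1.1] conjectured that a positive integer lens space surgery forces the correction term of the L-space homology sphere to be $0$ or $2$. The parallel problem for simple knots with $S^1\times S^2$ surgeries was recently solved by Greene, Liang and Luecke [GLL].

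### New results

**Theorem A.** *Let $K$ be a knot in an L-space homology sphere $Y$, and suppose that $K(p/b)$ is a lens space with $b\ge2$. Then, up to a homeomorphism that may reverse orientation, $(Y,K)$ is one of the following:*

1. *the unknot or a torus knot in $S^3$;*
2. *one of the three exceptional fibres of $\mathcal P$;*
3. *the $(7,2)$-cable of the fibre of order $3$ in $\mathcal P$, with $p/b=27/2$.*

Caudell's main theorem is the case $Y=\mathcal P$, $b=2$. Here the identity of $Y$ is part of the conclusion.

**Theorem B (Rasmussen's conjecture).** *A simple knot in $L(p,q)$ with an integer homology sphere surgery and genus less than $(p+1)/2$ is a Berge knot or a Tange knot.*

**Theorem C.** *Let $K$ be a knot in an L-space homology sphere $Y$, and suppose that $K(p)$ is a lens space for a positive integer $p$. Then there is a Berge knot $K_0\subset S^3$ or a Tange knot $K_0\subset\mathcal P$ such that $K_0(p)\cong K(p)$ and the dual knots are homologous. If $p\ge2g(K)$, then $d(Y)\in\{0,2\}$ and $\widehat{HFK}(K)\cong\widehat{HFK}(K_0)$.*

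Theorem C extends the realization theorems of Greene and Caudell, and its proof uses neither. It proves Tange's conjecture except at the slope $p=2g-1$. The statement about homology classes was anticipated for $\mathcal P$ in [C] but not proved there. For integer slopes we do not claim to determine $(Y,K)$ itself.

### The Berge and Tange lists

Let $c_1,c_2$ be the cores of the Heegaard solid tori of $L$. The *coordinates* of $\kappa\in H_1(L)$ are the residues $(k,k')$ with $\kappa=kc_1=k'c_2$. If $\kappa$ is a generator, then the triple $(p;k,k')$, up to the signs and order of $k,k'$, determines $(L,\pm\kappa)$ up to homeomorphism. Each nonzero class contains a unique simple knot.

The self-linking number of $\kappa$ is $\pm kk'/p$. Hence the dual knot of a $p/b$ surgery on a homology sphere satisfies $bkk'\equiv\pm1\pmod p$.

Suppose $kk'\equiv\pm1$. We call $\kappa$ a *Berge class* or a *Tange class* if $(p,\ell)$ is on the corresponding list below, for some integer $\ell$ congruent to $\pm k$ or $\pm k'$. The simple knots in these classes, and their surgery duals in $S^3$ or $\mathcal P$, are the Berge and Tange knots.

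Berge's list, as tabulated in [R] and [G1, §1.2], is as follows. Allowing negative $\ell$ accounts for the remaining subtypes, and type VI is contained in type V.

- **I, II.** $p=i\ell\pm1$, with $\gcd(i,\ell)=1$ or $2$.
- **III.** $p\equiv\pm(2\ell+1)d\pmod{\ell^2}$, with $d\mid\ell-1$ and $(\ell-1)/d$ odd.
- **IV.** $p\equiv\pm(\ell-1)d\pmod{\ell^2}$, with $d\mid2\ell+1$.
- **V.** $p\equiv\pm(\ell-1)d\pmod{\ell^2}$, with $d\mid\ell-1$ and $d$ odd.
- **VII, VIII.** $\ell^2\pm(\ell+1)\equiv0\pmod p$.
- **IX, X.** $11p=2\ell^2+\ell+1$.

Tange's list [T, §4] consists of $(p,\ell)=(191,15)$ and the following families, where $t\in\mathbb Z\setminus\{0\}$.

| | $p$ | $\ell$ | | $p$ | $\ell$ |
|---|---|---|---|---|---|
| (a) | $14t^2+7t+1$ | $7t+2$ | (g′) | $69t^2+29t+3$ | $23t+5$ |
| (b) | $20t^2+15t+3$ | $5t+2$ | (h) | $85t^2+19t+1$ | $17t+2$ |
| (c) | $30t^2+9t+1$ | $6t+1$ | (h′) | $85t^2+49t+7$ | $17t+5$ |
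| (d) | $42t^2+23t+3$ | $7t+2$ | (i) | $99t^2+35t+3$ | $11t+2$ |
| (d′) | $42t^2+47t+13$ | $7t+4$ | (i′) | $99t^2+53t+7$ | $11t+3$ |
| (e) | $52t^2+15t+1$ | $13t+2$ | (j) | $120t^2+16t+1$ | $12t+1$ |
| (e′) | $52t^2+63t+19$ | $13t+8$ | (k) | $120t^2+20t+1$ | $20t+2$ |
| (f) | $54t^2+15t+1$ | $27t+4$ | (l) | $120t^2+36t+3$ | $12t+2$ |
| (f′) | $54t^2+39t+7$ | $27t+10$ | (m) | $120t^2+104t+22$ | $12t+5$ |
| (g) | $69t^2+17t+1$ | $23t+3$ | | | |

### Results used

Put $\Theta(\kappa)=\max_{\mathfrak s}|d(L,\mathfrak s+\kappa)-d(L,\mathfrak s)|$.

**(F1)** [OS2] Let $\Lambda$ be the positive definite linear lattice of $L$, of rank $n$. Then $\mathrm{Spin}^c(L)=\mathrm{Char}(\Lambda)/2\Lambda$, and $v\in\Lambda^*$ acts by $\chi\mapsto\chi+2v$. Up to a global sign, $d(L,\mathfrak s)=\min_{\chi\in\mathfrak s}(|\chi|^2-n)/4$.

**(F2)** [NW] If a knot of genus $g$ represents a generator $\kappa$, then $\Theta(\kappa)\le1+(2g-1)/p$.

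**(F3)** [RR] Let $K$ be a knot of genus $g\ge1$ in an L-space homology sphere, with $K(p/b)$ a lens space and $p/b>0$. Then $p/b\ge2g-1$. If the inequality is strict, the dual knot is Floer simple, meaning that its knot Floer homology has rank $p$.

**(F4)** [Ba, Theorem 1.1], [H, Proposition 3.3] A Floer simple knot that generates $H_1(L)$ and has $p\ge4g-1$ is simple.

**(F5)** [OS1], [OS3], [T, §§2–3] In the setting of Theorem C, let $\kappa$ be the dual class. There is a labelling $\mathfrak s_i=\mathfrak s_0+i\kappa$ such that
$$d(K(p),\mathfrak s_i)=d(Y)+\frac{(p-2i)^2-p}{4p}-2t_{\min(i,p-i)}\qquad(0\le i\le p).$$
Here the $t_i$ are the torsion coefficients of the Alexander polynomial $\Delta_K$, and $t_i-t_{i+1}\in\{0,1\}$ for $i\ge0$. Moreover, $\Delta_K$ and $d(Y)$ determine $\widehat{HFK}(K)$.

We will bound $\Theta$ below by a sum $S$ over the edges of a planar graph. Apart from an extremal case, the inequality $S<2$ forces the classes of interest to be sums of at most two edges, and these can be classified by hand. The use of cut and flow lattices, and of sign vectors as short characteristic covectors, is inspired by Greene [G2]. The use of (F4) follows Caudell [C].

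## 2. An edge sum

Let $L=L(p,q)$ and $p/q=[a_1,\dots,a_n]^-$, with all $a_i\ge2$. Define $\gamma_i=(A_i,B_i)$ by
$$\gamma_0=(0,p),\qquad\gamma_1=(1,q),\qquad\gamma_{i+1}=a_i\gamma_i-\gamma_{i-1},$$
and put $h_j=\gamma_{j+1}-\gamma_j$. The $A_i$ strictly increase and the $B_i$ strictly decrease. We have
$$\gamma_{n+1}=(p,0),\qquad B_n=1,\qquad B_i\equiv qA_i\pmod p,\qquad A_{i+1}B_i-A_iB_{i+1}=p.$$
In the chain link description of $L$, the first and last meridians are the cores, and the $i$-th meridian has coordinates $\gamma_i$. We identify a class with its coordinates.

Let $G$ be the graph with vertices $0,1,\dots,n$, where $n+1$ also denotes $0$, and with the following oriented edges:

- *rim edges* $f_j$ from $j$ to $j+1$, for $0\le j\le n$, labelled $h_j$;
- $a_i-2$ *spokes* from $0$ to $i$, for $1\le i\le n$, labelled $\gamma_i$.

Call $f_0,f_n$ the *end edges*, and the other rim edges *inner*. Order the edge set $E$ as follows: $f_0$, the spokes at $1$, $f_1$, the spokes at $2$, and so on. The first coordinate $A_f$ of the label of an edge $f$ satisfies $0<A_f<p$.

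A real function $x$ on the vertices has a coboundary $\partial x\in\mathbb R^E$. We normally take $x_0=x_{n+1}=0$. Let $\Lambda\subset\mathbb Z^E$ be the lattice of integer coboundaries; it is the linear lattice of $L$. Its orthogonal complement $\Lambda'\subset\mathbb Z^E$ is the lattice of integer cycles. Orthogonal projection maps $\mathbb Z^E$ onto $\Lambda^*$, so
$$H_1(L)=\Lambda^*/\Lambda=\mathbb Z^E/(\Lambda\oplus\Lambda').$$

The vector $v=\partial x$ lies in $\Lambda^*$ exactly when the numbers $D_l=a_lx_l-x_{l-1}-x_{l+1}$ are integers. It then represents $\sum D_l\gamma_l$. The projection of a spoke at $i$ has $D=\delta_i$. The projection of $f_j$ has $D=\delta_{j+1}-\delta_j$, where $\delta_0=\delta_{n+1}=0$. Thus every edge represents its label.

Inverting the tridiagonal matrix gives
$$X_l:=px_l=\sum_iD_iA_{\min(i,l)}B_{\max(i,l)},\qquad p|v|^2=\sum_lD_lX_l.\tag{1}$$
Consequently, if $v$ represents $(k,k')$, then
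$$X_l\equiv A_lk',\qquad pv_f\equiv A_fk',\qquad p|v|^2\equiv kk'\pmod p.\tag{2}$$
We will often use the telescoping identity
$$\sum_{l=r}^s(a_l-2)X_l=p\sum_{l=r}^sD_l+(X_{s+1}-X_s)-(X_r-X_{r-1}).\tag{3}$$

For any $v\in\Lambda^*$ representing $\kappa$, define
$$S(\kappa)=\sum_{f\in E}\{v_f\}\bigl(1-\{v_f\}\bigr),$$
where braces denote fractional parts. We have $|t|-t^2\le\{t\}(1-\{t\})$, with equality for $|t|\le1$. So every $w\in\mathbb R^E$ with $w_f\equiv\pm v_f\pmod1$ satisfies
$$S(\kappa)\ge\|w\|_1-|w|^2,\quad\text{with equality if all }|w_f|\le1.\tag{4}$$
Equality holds for the representative $v=\partial x$ with all $x_l\in[0,1)$. In particular $pS(\kappa)\in\mathbb Z$.

**Lemma 1.** $S(\kappa)\le\Theta(\kappa)$.

*Proof.* Take $v\in\Lambda^*$ attaining equality in (4), and choose $\varepsilon\in\{\pm1\}^E$ with $\varepsilon\cdot v=\|v\|_1$. The projection $\chi\in\Lambda^*$ of $\varepsilon$ is characteristic. It is shortest in its coset of $2\Lambda$, because for $\lambda\in\Lambda$,
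$$|\chi+2\lambda|^2-|\chi|^2=4\sum_f(\lambda_f^2+\varepsilon_f\lambda_f)\ge0.$$
By (F1), $\Theta(\kappa)\ge(|\chi|^2-|\chi-2v|^2)/4=\|v\|_1-|v|^2$. ∎

**Lemma 2.** *Let $z\in\mathbb Z^E$ be a shortest representative of $\kappa$. Write $z=v+v'$, with $v\in\Lambda\otimes\mathbb R$ and $v'\in\Lambda'\otimes\mathbb R$. Then $|v|^2\le S(\kappa)$ and $|v'|^2\le S(\kappa)$.*

*Proof.* The vectors $v=\partial x$ and $v'$ are shortest in their cosets of $\Lambda$ and $\Lambda'$. Put $\lambda_t=\partial\mathbf 1_{\{x>t\}}\in\Lambda$. Then
$$2v\cdot\lambda_t\le|\lambda_t|^2,\qquad v=\int\lambda_t\,dt,\qquad\|v\|_1=\int|\lambda_t|^2\,dt.$$
Hence $2|v|^2\le\|v\|_1$. Similarly, $v'$ is a positive combination of simple cycles whose edge directions agree with those of $v'$, so $2|v'|^2\le\|v'\|_1$. Now apply (4) to $v$ and to $v'=z-v$. ∎

Call $|z|^2$ the *length* of $\kappa$. Call $\kappa$ *extremal* if $|v|^2=S(\kappa)$ or $|v'|^2=S(\kappa)$.

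We use three symmetries. Each is a signed bijection of edges that preserves $S$, length and extremality.

- **Negation** replaces $\kappa$ by $-\kappa$.
- **Reversal** reverses the chain and exchanges $k$ with $k'$. It reverses the order of the edges and the orientations of the rim edges.
- **Duality** replaces $G$, drawn with its spokes inside the rim, by its planar dual. This is the graph of $p/(p-q)$. Duality preserves the order of the edges, exchanges spokes with inner rim edges, and takes end edges to end edges. The dual orientations are the standard ones except on the last edge. It exchanges $\Lambda$ with $\Lambda'$, and sends $(k,k')$ to $(k,-k')$.

## 3. Extremal classes

**Proposition 3.** *Let $\kappa$ be an extremal generator with $S(\kappa)=1+\frac{p-1}{bp}$ for an integer $b\ge1$. If $b=1$, then $\kappa$ is a Tange class. If $b\ge2$, then up to the signs and order of $k,k'$, the data $(p;k,k';b)$ are one of*
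$$(5;2,3;4),\ (7;2,3;6),\ (7;2,5;2),\ (13;2,5;4),\ (22;3,5;3),\ (27;4,10;2).$$

*Proof.* By duality, assume $|v|^2=S$. For every shortest $v=\partial x$, equality then holds throughout the proof of Lemma 2. So $2v\cdot\lambda_t=|\lambda_t|^2$, and $v-\lambda_t$ is again shortest.

By (2), the values of $x$ are distinct modulo $1$. We may therefore repeatedly lower the highest vertex by $1$, keeping $v$ shortest. Eventually $\max x-\min x<1$, and from then on each vertex is highest in turn. This gives, for every vertex $i$,
$$\sum_{\text{edges joining }i\text{ to some }l}\{x_i-x_l\}=\tfrac12\deg i.\tag{5}$$
The left side is the integer $v\cdot\partial\mathbf 1_{\{i\}}$ at that stage, so all degrees are even.

From now on use the shortest representative with $x_0=0$ and $0<x_l<1$ for $1\le l\le n$. It satisfies $\|v\|_1=2S$. Put $R=\deg0$. By (5), the edges at $0$ contribute $R/2$ to $\|v\|_1$. Thus $R\le6$, and $R\le4$ if $b\ge2$.

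Call $s_l=\{x_{l+1}-x_l\}$ the *slope* of $f_l$. Along $f_l$, the function $x$ either ascends by $s_l$ or descends by $1-s_l$. By (5),
$$s_l=s_{l-1}+(a_l-2)\bigl(x_l-\tfrac12\bigr).$$
Also $k'\equiv ps_0$ and $k\equiv-ps_n$. Put
$$\Delta=p(2-S)=p-(p-1)/b.$$
Then $\Delta=1$ if $b=1$, and $\Delta>p/2$ if $b\ge2$.

**Case $R=2$.** Here $G$ is a $p$-cycle and $k'\equiv-k$. Taking $1\le k\le p/2$, we have $pS=k(p-k)$, so $k\in\{2,3\}$.

For $k=2$ we get $b(p-4)=p-1$, so $(p,b)=(5,4)$ or $(7,2)$. For $k=3$ we get $b(2p-9)=p-1$, so $(p,b)=(8,1)$. The last is family (b) with $t=-1$.

**Case $R=4$.** One vertex carries two spokes. Let its value be $x$; by negation, assume $x\ge\frac12$. Let the rim arc before it have $w$ edges, slope $\mu$ and $\alpha'$ descents. Let the arc after it have $u$ edges, slope $y=\mu+2x-1$ and $\alpha$ ascents. Then $p=2uw+u+w$ and
$$S=2x+\alpha'(1-\mu)+\alpha y.$$
If $\alpha,\alpha'\ge1$, then $S\ge4x\ge2$. So after reversal we may assume $\alpha'=0$.

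Put $a=u-\alpha\ge1$. The equations $x=w\mu$ and $x+uy=a$ give
$$p\mu=u+a,\qquad py=(2w+1)a-w,$$
$$\Delta=2w+2a+(3w+2)\alpha-(2w+1)a\alpha.$$

Suppose first that $b=1$, so $\Delta=1$.

- If $\alpha=0$, then $\Delta=2(u+w)>1$. If $a=1$, then $\Delta=(u+1)(w+1)>1$.
- If $a=2$, then $w(\alpha-2)=3$. This gives $(p,k')=(22,9)$ or $(38,7)$.
- If $\alpha=1$, then $(2w-1)a=5w+1$, so $(w,a)=(1,6)$ or $(4,3)$. This gives $(p,k')=(22,-9)$ or $(40,7)$.
- If $a\ge3$ and $\alpha\ge2$, then $\Delta$ decreases in both $a$ and $\alpha$, so $\Delta\le4-4w\le0$.

The solutions are families (a), (b), (c) with $t=1$.

Now suppose $b\ge2$. For $a\ge2$ and $\alpha\ge1$, the quantity
$$2\Delta-p=3w+(3-2w)a+(4w+3)\alpha-(4w+2)a\alpha$$
decreases in both $a$ and $\alpha$, so it is at most $5-5w\le0$. Hence $a=1$ or $\alpha=0$. We use the equation $b(p-\Delta)=p-1$.

- If $a=1$, the coordinates are $u+1,w+1$ up to sign, and $(b-2)(uw-1)=u+w+1$. Thus $\{u,w\}$ is $\{1,2\}$, $\{1,4\}$ or $\{2,4\}$. These give $(7;2,3;6)$, $(13;2,5;4)$ and $(22;3,5;3)$.
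- If $\alpha=0$, the coordinates are $2u,2w$ up to sign, and $b(2uw-u-w)=2uw+u+w-1$. Say $u\le w$. If $u=1$, then $w=2$ or $4$, giving $(7;2,3;6)$ and $(13;2,5;4)$ again. If $u\ge2$, then $b\ge2$ forces $(2u-3)(2w-3)\le7$. The only solution is $(u,w)=(2,5)$, which gives $(27;4,10;2)$.

**Case $R=6$.** Here $b=1$. There are two pairs of spokes, possibly at the same vertex, with values $x,x'$. They divide the rim into arcs with $u\ge1$, $w\ge0$ and $u'\ge1$ edges. Write the three slopes as $1-y$, $\mu$, $y'$, so that
$$y=2x-\mu,\qquad y'=\mu+2x'-1.$$
If $w=0$, take $\mu$ to be the average of the outer slopes; these formulas still hold.

Let $\alpha$ count the descents on the first arc, and $\alpha'$ the ascents on the last. If $V$ is the total variation along the middle arc, then
$$2S=3(x+x')+2\alpha y+2\alpha'y'+V.$$
By negation, assume $x+x'\ge1$. Then $V<1$, so the middle arc cannot contain both an ascent and a descent. After reversal, $x'=x+w\mu$.

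Put $U=2u+1$, $U'=2u'+1$, $a=u-\alpha$ and $c=\alpha'+1$. Then $1\le a\le u$ and $1\le c\le u'$. The outer arcs give
$$Ux=a+u\mu,\qquad U'(1-x')=c+u'\mu.$$
Since $p=wUU'+uU'+u'U$, it follows that $\mu=T/p$, where $T=UU'-aU'-cU$. Substitution gives
$$S=1-\mu+\frac{a(U-2a+\mu)}U+\frac{c(U'-2c+\mu)}{U'}.\tag{6}$$
Equivalently,
$$UU'\Delta=T^2-pQ,\qquad\text{where }Q=a(U-2a)U'+c(U'-2c)U-UU'.$$
Negation followed by reversal exchanges $(u,a)$ with $(u',c)$.

The right side of (6) decreases in $\mu$, because $T>0$. Since $\mu<1$,
$$2>S>\frac{2a(u+1-a)}U+\frac{2c(u'+1-c)}{U'}.$$
The second term is at least $2u'/U'\ge2/3$. If $1<a<u$, the first term is at least $4(u-1)/U$, which forces $(u,a)=(3,2)$ and $u'\le2$. For $(u',c)=(1,1),(2,1),(2,2)$, the pair $(Q,\,T^2-UU')$ is then $(4,43),(16,289),(9,86)$. This is impossible, since $\Delta=1$ requires $Q\mid T^2-UU'$.

Hence $a\in\{1,u\}$, and likewise $c\in\{1,u'\}$. Up to symmetry there are three possibilities.

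- If $a=u$ and $c=u'$, then $\Delta=(w+1)(u+u'+1)>1$.
- If $a=c=1$ and $u,u'\ge2$, then $\Delta=u+u'+1-wQ$, with $Q=4uu'-2u-2u'-3>u+u'$. So $\Delta\ne1$.
- If $a=u$ and $c=1$, then $k'=3u'+wU'$ and
$$\Delta=4-(u-2)(u'-2)-w(2uu'-3u-2).$$

In the last case, $\Delta=1$ is impossible for $u'=1$ or $u=2$. For $u'=2$ it says $w(u-2)=3$. For $u=1$ it says $w(2u'-5)=u'+1$. For $u,u'\ge3$ it forces $w=0$ and $(u-2)(u'-2)=3$. The solutions are the following members of Tange's families, all with $t=1$.

| $(u,w,u')$ | $(3,3,2)$ | $(5,1,2)$ | $(1,4,3)$ | $(1,1,6)$ | $(3,0,5)$ | $(5,0,3)$ |
|---|---|---|---|---|---|---|
| $(p,k')$ | $(134,21)$ | $(102,11)$ | $(100,37)$ | $(70,31)$ | $(68,15)$ | $(68,9)$ |
| family | (e′) | (d′) | (f′) | (f) | (e) | (d) |

This completes the proof. ∎

## 4. Non-integer surgeries

**Proposition 4.** *Suppose $b\ge2$, $bkk'\equiv\pm1\pmod p$ and $S(\kappa)<1+1/b$. Up to the signs and order of $k,k'$, one of the following holds.*

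1. *$\kappa$ is the class of a core, and $S(\kappa)=1-1/p$.*
2. *$(k,k')=(r,s)$ with $r,s\ge2$ coprime and $brs=ep\pm1$, where $e=1$ or $\{r,s,e\}=\{2,3,5\}$.*
3. *$(p;k,k')=(27;4,10)$ and $b=2$.*

*In cases 2 and 3, $S(\kappa)>1$.*

*Proof.* By Lemma 2, the length of $\kappa$ is at most $2S<3$.

Suppose the length is $1$. After duality and negation, we may assume $D=\delta_i$. Then $\kappa=\gamma_i=(r,s)$, with $rs=p|v|^2\le p$. The integers $r,s$ are coprime, since they are units modulo $p$ and their gcd divides $p$.

By (1) and (3), the rim contributes $2rs$ to $\|pv\|_1$, and the spokes contribute $p-r-s$. Equality holds in (4), so
$$pS=p+rs-r-s.$$
If $r=1$ or $s=1$, we are in case 1. Otherwise write $brs=ep\pm1$ with $e\ge1$. The hypothesis gives $b(rs-r-s)\le p-1$, and hence
$$eb(rs-r-s)\le ep-e\le brs.$$
Thus $1/r+1/s+1/e\ge1$. Since $r,s,e$ are pairwise coprime, we are in case 2.

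Suppose the length is $2$, and write $\max(|v|^2,|v'|^2)=1+\theta$. By Lemma 2,
$$0\le bp\theta\le bp(S-1)\le p-1.$$
By (2), $bp\theta$ is a multiple of $b$ congruent to $\pm1$ modulo $p$. It must therefore equal $p-1$. So $\kappa$ is extremal, with $S=1+\frac{p-1}{bp}$. Each of the six possibilities in Proposition 3 falls under case 2 or case 3. ∎

**Proof of Theorem A.** Orient $Y$ so that $p/b>0$. If $g=0$, then $Y$ is a connected summand of the lens space, so $K$ is the unknot in $S^3$.

Suppose $g\ge1$. By (F3), $p\ge b(2g-1)+1\ge4g-1$, and the dual knot $J$ is Floer simple. By (F4), $J$ is simple. Lemma 1 and (F2) give $S([J])<1+1/b$, so Proposition 4 applies. Case 1 would make $J$ a core, contrary to $g\ge1$.

In case 2, let $K_0$ be a fibre of order $e$ in $\Sigma(r,s,e)$, with the ambient orientation for which the fibre slope is $rs/e$. This is a torus knot in $S^3$ or an exceptional fibre of $\mathcal P$. The slope $p/b$ has distance one from $rs/e$. So $K_0(p/b)$ is a lens space, and the dual knot is a regular fibre, with coordinates $(r,s)$.

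In case 3, let $F\subset\mathcal P$ be the fibre of order $3$, with fibre slope $10/3$, and let $K_0$ be its $(7,2)$-cable. Surgery of slope $27/2$ on $K_0$ turns the neighbourhood of $F$ into a solid torus in which the dual knot has winding number two. Moreover $K_0(27/2)=F(27/8)$. As in the previous paragraph, this is a lens space in which the dual of $F$ has coordinates $(2,5)$. So the dual of $K_0$ has coordinates $(4,10)$.

In both cases the dual of $K_0$ is simple, by the argument applied to $J$, and it has the same triple $(p;k,k')$ as $J$. The exteriors of $K$ and $K_0$ are therefore homeomorphic, by a map matching the lens space slopes and the Seifert longitudes.

Since $p\ge3$ and $\gcd(p,b)=1$, we have $p\nmid2b$. So the meridian is the only slope at distance $1$ from the longitude and distance $b$ from $p/b$. The homeomorphism thus also matches the meridians, and it extends to the pairs. ∎

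## 5. Integer surgeries

**Theorem 5.** *If $kk'\equiv\pm1\pmod p$ and $S(\kappa)<2$, then $\kappa$ is a Berge class or a Tange class.*

### 5.1. Reduction to three cases

If $\kappa$ has length $1$, then as in Proposition 4 we may take $\kappa=(r,s)$, with $r,s$ coprime and $rs\le p$. So $rs\in\{1,p-1\}$, which is type I. Assume now that the length is at least $2$; in particular $p\ge3$.

By (2), both $p|v|^2$ and $p|v'|^2$ are congruent to $\pm1$ modulo $p$. By Lemma 2, both are at most $pS\le2p-1$. If either equals $2p-1$, then Proposition 3 applies with $b=1$.

Otherwise both are at most $p+1$. Then $z$ is a signed sum of two distinct edges, and
$$p|v|^2=p+\eta,\qquad\eta=\pm1.$$
This remains true after any symmetry, possibly with the other value of $\eta$. We also have
$$|pv_f|\ge2\quad\text{for every edge }f.\tag{7}$$
Indeed, $pv_f\equiv A_fk'\not\equiv0$. If $A_fk'\equiv\pm1$, then $A_f\equiv\pm k$, and $\kappa$ would have length $1$.

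Call a pair of edges *mixed* if the earlier edge is a spoke or $f_0$, and the later edge is a rim edge. Two inner rim edges become two spokes under duality. In a pair of spokes, a spoke at $1$ or $n$ can be replaced by the parallel end edge. Every pair that does not consist of two spokes or two inner rim edges is mixed, possibly after reversal. Finally, duality followed by reversal takes mixed pairs to mixed pairs and changes the relative sign of the two edges.

It therefore suffices to treat these cases:

- $z$ is a difference of spokes at $i$ and $j$, with $1<i<j<n$;
- $z$ is a sum of spokes at $i$ and $j$, with $1<i\le j<n$;
- $\kappa=\gamma_i+h_j$ and $D=\delta_i-\delta_j+\delta_{j+1}$, with $1\le i\le j\le n$.

### 5.2. A difference of spokes

Here $D=\delta_i-\delta_j$. Put $A=A_i\ge2$ and $C=B_j\ge2$. Up to sign, the coordinates are $k=A_j-A_i$ and $k'=B_i-B_j$. By (1), $X_i=Ak'$, $X_j=-Ck$ and $Ak'+Ck=p+\eta$.

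The rim contributes at least $2(p+\eta)$ to $\|pv\|_1$, and the two spokes contribute $p+\eta$. Hence
$$2p-1\ge pS\ge2(p+\eta)+\sum_{\text{other spokes }f}|pv_f|.$$
So $\eta=-1$, and by (7) there are no other spokes.

Put $m=j-i$. Then $h_i=(A+1,-C-1)$, so $k=m(A+1)$, $k'=m(C+1)$, and
$$p=A(C+1)+C(A+1)+m(A+1)(C+1).$$
The equation $Ak'+Ck=p-1$ becomes $(m-2)(AC-1)=A+C+1$. This forces $(A-1)(C-1)\le3$, and the only solution is $\{A,C\}=\{2,4\}$, $m=3$. We obtain $(67;9,15)$, which is family (i) with $t=-1$.

### 5.3. A sum of spokes

Again put $A=A_i\ge2$ and $C=B_j\ge2$. Now $k=A_i+A_j$ and $k'=B_i+B_j$. Write
$$X=X_i=Ak',\qquad X'=X_j=Ck,\qquad W=\min_{i\le l\le j}X_l.$$
Then $X+X'=p+\eta$, and $W\ge4$ by (1).

The rim contributes at least $2(X+X'-W)$ to $\|pv\|_1$. By (3), the spokes contribute $2p-k-k'$. So (4) gives
$$k+k'\ge X+X'-2W+1.\tag{8}$$

If $i=j$, then $(k,k')=(2A,2C)$ and $kk'=p+\eta$. Also $\gcd(A,C)$ divides $p$, so it equals $1$. This is type II.

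Assume $i<j$. Then $k,k'\ge7$, because $a_i,a_j\ge3$.

**Case 1: no spoke lies strictly between $i$ and $j$.** Put $m=j-i$ and $M=m+1$, and write $h_i=(2A+u,-2C-w)$. Then
$$k=2MA+mu,\qquad k'=2MC+mw,$$
$$p=A(2C+w)+C(2A+u)+m(2A+u)(2C+w).$$
The equation $X+X'=p+\eta$ becomes $M(Aw+Cu)+muw=-\eta$. Thus $u,w,M$ are pairwise coprime, $u$ and $w$ are nonzero, and
$$wk+uk'=-2\eta,\qquad kk'=Mp+\eta.$$
In particular $u$ and $w$ have opposite signs. After reversal, write $u=-r<0$ and $w=s>0$.

Put $Z=(rk'+sk)/2$. Then $X-X'=mZ/M$, so $W=X'$. By (8),
$$\frac mMZ+1\le k+k'=\frac{Z-\eta}s+\frac{Z+\eta}r<\Bigl(\frac1r+\frac1s\Bigr)Z+1.$$
Hence $1/r+1/s+1/M>1$.

If $r\le s$, put $(\ell,\ell')=(k,k')$. Otherwise put $(\ell,\ell')=(-k',-k)$ and exchange the names $r,s$. In both cases $r\le s$ and
$$r\ell'-s\ell=2\eta,\qquad\ell\ell'=Mp+\eta,\qquad(\ell,\ell')\equiv(-mr,\,ms)\pmod{2M}.$$

If $r=1$, then $d=(\ell-1)/M$ is an odd integer, and $Mp\equiv\eta(2\ell-1)\pmod{\ell^2}$. Multiplying by $-d(\ell+1)$ gives $p\equiv-\eta d(\ell-1)\pmod{\ell^2}$. This is type V.

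Otherwise $\{r,s,M\}=\{2,3,5\}$. The displayed conditions give $\eta\equiv-rs\pmod M$, and their solutions are as follows.

| $(r,s,M)$ | $\eta$ | $(\ell,\ell')$ | family |
|---|---|---|---|
| $(3,5,2)$ | $-1$ | $(12t+1,\ 20t+1)$ | (j) |
| $(2,3,5)$ | $-1$ | $(20t+2,\ 30t+2)$ | (k) |
| $(2,5,3)$ | $-1$ | $(12t+2,\ 30t+4)$ | (l) |
| $(3,5,2)$ | $1$ | $(12t+5,\ 20t+9)$ | (m) |

Here $t\ne0$, since $|\ell|\ge7$.

**Case 2: some spoke lies strictly between $i$ and $j$.** Put
$$\sigma=A_i-A_{i-1},\quad\sigma'=B_j-B_{j+1},\quad y=X_i-X_{i+1},\quad y'=X_j-X_{j-1}.$$
Call the spokes at $i,\dots,j$, other than the two in $z$, *extra*. Let $\Omega$ be the sum of $pv_f$ over the extra spokes. By (3) and (8),
$$\Omega=X+X'-2\eta-\sigma k'-\sigma'k\le2W-1-2\eta-(\sigma-1)k'-(\sigma'-1)k.$$
Each extra spoke contributes at least $W$, so there are at most two.

Suppose there are two. Then $\eta=-1$, $\sigma=\sigma'=1$ and $\Omega\le2W+1$, so their values differ by at most $1$. If one is at $i$ or $j$, then $X_l$ is affine in $l$ between the two, contradicting (7). So both lie strictly between $i$ and $j$, and (3) gives $y+y'=\Omega$. Hence
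$$X+X'\ge2W+\Omega\ge2\Omega-1.$$
But $A,C\ge2$ gives $\Omega=X+X'+2-k-k'\ge(X+X')/2+2$, a contradiction.

So there is exactly one extra spoke, at a vertex $i+m=j-m'$ with $m,m'\ge1$. Its value is $y+y'$, and therefore
$$X=(m+1)y+y',\qquad X'=y+(m'+1)y'.$$
The equations $D_i=D_j=1$ become
$$\sigma k'=(m'+1)y'-\eta,\qquad\sigma'k=(m+1)y-\eta.$$
Thus $y,y'>0$ and $W=y+y'$. Inequality (8) now reads
$$k+k'\ge my+m'y'+1.\tag{9}$$
If $\sigma,\sigma'\ge2$, these relations force $m=m'=1$, $\eta=-1$ and $\sigma=2$. Then $2k'=2y'+1$, which is impossible. After reversal we may therefore assume $\sigma=1$.

Now
$$k\le B_{j+1}k=X'-\sigma'k=k'-my+2\eta.\tag{10}$$
Hence $my\le k'-5$. Also $y'\le(k'+1)/2$, so
$$Ak'=(m+1)y+y'<\Bigl(\frac32+\frac1m\Bigr)k'.$$
It follows that $m=1$ and $A=2$. The chain therefore begins $2,3,3$, and $k=8m'+7$.

The equation $2k'=2y+y'$ gives $y'=2\omega$ and $y=(2m'+1)\omega-\eta$ for an integer $\omega$. Relations (9) and (10) become
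$$(2m'-1)\omega\le k-1,\qquad\omega=B_{j+1}k-2\eta.$$
These force $m'=1$, $k=15$, $\eta=1$ and $\omega=13$. Then $X=102$, $X'=90$ and $p=191$. This is Tange's sporadic class.

### 5.4. A mixed pair

We reduce this case to Proposition 4, applied to a smaller lens space.

Write $\gamma_i=(A,B)$ and $h_j=(H,-C)$, so that $k=A+H$ and $k'=B-C$. By (1),
$$X_l=\begin{cases}k'A_l,&l\le i,\\ AB_l-CA_l,&i\le l\le j,\\ kB_l,&l>j.\end{cases}$$
In particular $X_i=Ak'$ and $X_{j+1}-X_j=p-Ck$, so $p|v|^2=p+Ak'-Ck$. Let $N$ be the positive integer $(AC+BH)/p$. Then
$$Ak'-Ck=\eta,\qquad kk'=Np+\eta.\tag{11}$$

Replace $j$ by the least index at least $i$ with the same vector $h_j$. This changes neither $\kappa$ nor (11). If $j=i$, then $N=1$ and we have type I. Otherwise $a_j\ge3$.

**The smaller lens space.** Consider the chain $(a_{i+1},\dots,a_{j-1},a_j-1)$, which has $\nu=j-i$ entries. We mark its data with hats. The vectors $\gamma_i,\dots,\gamma_j,h_j$ satisfy its recurrence. Hence its determinant is $N\ge2$, and
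$$N\gamma_{i+l}=\hat B_l\gamma_i+\hat A_lh_j\qquad(0\le l\le\nu).\tag{12}$$
Let $\hat\kappa$ be the difference of its two cores:
$$\hat\kappa=\hat\gamma_1-\hat\gamma_\nu=(\hat k,\hat k')=(1-\hat A_\nu,\ \hat B_1-1).$$

**Claim.** $S(\hat\kappa)<1/A+1/C$.

*Proof.* Put $\tau_l=(\hat B_l-\hat A_l)/N$ and $y_l=\tau_l-\tau_{l+1}$. The $\tau_l$ decrease from $\tau_0=1$ to $\tau_{\nu+1}=-1$, and $\tau_\nu\le0$. Choose $m<\nu$ with $\tau_m>0\ge\tau_{m+1}$.

All $y_l$ are at most $1$. This is immediate for $l=0$. For $l\ge1$ it follows from
$$N=(\hat A_{l+1}-\hat A_l)\hat B_l+\hat A_l(\hat B_l-\hat B_{l+1}).$$
By (2), the vector with entries $\tau_l$ on the spokes and $y_l$ on the rim therefore gives equality in (4) for $\hat\kappa$.

We have $(\hat a_l-2)\tau_l=y_{l-1}-y_l$. Telescoping shows that this vector has $1$-norm $2+y_0+y_\nu-2y_m$. Summation by parts shows that its squared Euclidean norm is $y_0+y_\nu$. Thus
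$$S(\hat\kappa)=2-2y_m.$$

Return to the original graph, and put $\xi=X_{i+m}-X_{i+m+1}$. By (3), the sums of $(a_l-2)X_l$ over the ranges $[1,i+m]$, $[i+m+1,j]$ and $[j+1,n]$ are respectively
$$p-\xi-k',\qquad\xi-Ck,\qquad Ck-k.$$
Taking them with signs $+,-,+$ bounds the contribution of the spokes to $\|pv\|_1$ from below. The rim contributes at least $2(X_i-X_j+X_{j+1})$. So (4) gives
$$2p-1\ge pS(\kappa)\ge2p+(A-1)k'+(C-1)k-2\xi.$$

Let $Z=\max(Ak',Ck)$. By (12), $NX_{i+l}=\hat B_lAk'-\hat A_lCk$, so $\xi\le y_mZ$. Since $|Ak'-Ck|=1$,
$$2y_mZ\ge\Bigl(1-\frac1A\Bigr)Ak'+\Bigl(1-\frac1C\Bigr)Ck+1>\Bigl(2-\frac1A-\frac1C\Bigr)Z.$$
This proves the claim. ∎

**Identifying the class.** Taking $l=1$ and $l=\nu$ in (12) gives
$$k=NA_{i+1}-A\hat k'\ge N,\qquad k'=NB_j-C\hat k\ge N.$$
Also $\hat k\hat k'\equiv\hat k'-\hat k\pmod N$, because $\hat A_\nu\hat B_1\equiv1$.

If $A\le C$, put $(\ell,\ell',\rho,\rho')=(-k,-k',\hat k',\hat k)$. Otherwise put $(\ell,\ell',\rho,\rho')=(k',k,-\hat k,-\hat k')$ and exchange the names $A,C$. Put $b=AC$. In both cases $A\le C$, $|\ell|\ge N$, and
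$$C\ell-A\ell'=\eta,\qquad\ell\ell'=Np+\eta,$$
$$\ell\equiv A\rho,\qquad\rho\rho'\equiv\rho-\rho',\qquad b\rho\rho'\equiv\eta\pmod N.\tag{13}$$
When $A=1$, the first two equations give
$$Np=b\ell^2-\eta(\ell+1).\tag{14}$$

If $b=1$, then (14) is type VII or VIII. Suppose $b\ge2$. Since $1/A+1/C\le1+1/b$, the claim and (13) allow us to apply Proposition 4 to $\hat\kappa$.

*Suppose $\hat\kappa$ is the class of a core.* By (13), $(\rho+1)(\rho'-1)\equiv-1\pmod N$. Hence $N$ is odd, and $(\rho,\rho')\equiv(1,\tfrac12)$ or $(-\tfrac12,-1)$.

- If $A=1$ and $\rho\equiv1$, put $d=(\ell-1)/N$. Multiplying (14) by $-d(\ell+1)$ gives $p\equiv\eta d(2\ell+1)\pmod{\ell^2}$. This is type III.
- If $A=1$ and $\rho\equiv-\frac12$, put $d=(2\ell+1)/N$. Multiplying (14) by $d(1-2\ell)$ gives $p\equiv\eta d(\ell-1)\pmod{\ell^2}$. This is type IV.
- If $A\ge2$, the claim gives $1/A+1/C+1/N>1$. These three integers are pairwise coprime, so $\{A,C,N\}=\{2,3,5\}$. Since $N$ is odd and $b\equiv2\eta\pmod N$, we get $(A,C,N,\eta)=(2,5,3,-1)$. Then $\ell$ is odd and $\ell\equiv2\pmod3$, so $(-\ell,-\ell')=(6t+1,15t+2)$ with $t\ne0$. This is family (c).

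*Suppose $\hat\kappa$ is not the class of a core.* Then $S(\hat\kappa)>1$, so the claim gives $A=1$. By Proposition 4, $(\rho,\rho')\equiv(\pm r,\pm s)$ in some order, where $\{r,s\}=\{4,10\}$ in case 3. By (13), $N$ divides one of the four positive numbers $rs\pm r\pm s$.

In case 2 with $e=1$, we have $2rs-1\le N\le rs+r+s$. This forces $\{r,s\}=\{2,3\}$, $N=11$ and $b=2$. In case 2 with $\{r,s,e\}=\{2,3,5\}$, the four numbers are

- $1,5,7,11$ for $\{r,s\}=\{2,3\}$;
- $3,7,13,17$ for $\{r,s\}=\{2,5\}$;
- $7,13,17,23$ for $\{r,s\}=\{3,5\}$.

We keep those $N$ for which $brs=eN\pm1$ with $b\ge2$, and read off $\ell\equiv\rho$ and $\eta$ from (13). Equation (14) then identifies the family. The last row is case 3.

| $\{r,s\}$ | $N$ | $b$ | $\ell\bmod N$ | $\eta$ | family |
|---|---|---|---|---|---|
| $\{2,3\}$ | 11 | 2 | $2,\ 3$ | $-1$ | IX, X |
| $\{2,3\}$ | 5 | 4 | $-2$ | $-1$ | (b) |
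| $\{2,3\}$ | 7 | 6 | $2,\ 4$ | $1$ | (d), (d′) |
| $\{2,3\}$ | 11 | 9 | $2,\ 3$ | $1$ | (i), (i′) |
| $\{2,5\}$ | 7 | 2 | $-2$ | $-1$ | (a) |
| $\{2,5\}$ | 13 | 4 | $2,\ 8$ | $1$ | (e), (e′) |
| $\{2,5\}$ | 17 | 5 | $2,\ 5$ | $1$ | (h), (h′) |
| $\{3,5\}$ | 23 | 3 | $3,\ 5$ | $1$ | (g), (g′) |
| $\{4,10\}$ | 27 | 2 | $4,\ 10$ | $1$ | (f), (f′) |

For (a) and (b), the entry on Tange's list is $-\ell$. In every Tange family we have $t\ne0$, because $|\ell|\ge N$. This completes the proof of Theorem 5. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** The class $\kappa$ of the knot satisfies $kk'\equiv\pm1$. By Lemma 1 and (F2),
$$S(\kappa)\le1+\frac{2g-1}p<2.$$
Theorem 5 shows that $\kappa$ is a Berge or Tange class. A simple knot is determined by its class. ∎

**Proof of Theorem C.** Let $L=K(p)$, and let $\kappa$ be the dual class. By (F5), for $0\le i\le p/2-1$,
$$d(L,\mathfrak s_i)-d(L,\mathfrak s_{i+1})=\frac{p-2i-1}p-2(t_i-t_{i+1})\in(-2,1).$$
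If $p$ is odd, the difference at $i=(p-1)/2$ is zero. By the symmetry $i\mapsto p-i$, the remaining differences are the negatives of these. Hence $S(\kappa)\le\Theta(\kappa)<2$.

By Theorem 5, the simple knot in $\kappa$ is dual to a Berge or Tange knot $K_0\subset Y_0$, where $Y_0$ is $S^3$ or $\pm\mathcal P$. The two dual knots have the same self-linking number, so $K_0(p)\cong L$ as oriented manifolds. The negative definite plumbing bounded by $L$, together with the reversed surgery trace, is a negative definite filling of $Y_0$. So $d(Y_0)\ge0$ by [OS1], and thus $d(Y_0)\in\{0,2\}$.

Suppose $p\ge2g(K)$. Rasmussen [R, Theorem 2] shows that a knot in $L$ with an integer L-space homology sphere surgery and genus different from $(p+1)/2$ has the same knot Floer homology as the simple knot in its class. Therefore $\Delta_K=\Delta_{K_0}$. Summing (F5) over all $\mathrm{Spin}^c$ structures, for both $K$ and $K_0$, gives $d(Y)=d(Y_0)$. The last assertion of (F5) then gives $\widehat{HFK}(K)\cong\widehat{HFK}(K_0)$. ∎
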